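\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bmm}{\mathbf{m}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fh}{\mathfrak{h}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\newcommand{\step}[1]{\medskip\par\underline{#1}\ }

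\begin{document}

\title{Blowup on Cantor sets for mass-supercritical NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the focusing NLS has finite-energy solutions blowing up exactly on a Cantor set, in every dimension and for every mass-supercritical power. The Hausdorff dimension of this set can be any number in $[0,2s_c)$, where $s_c$ is the critical Sobolev exponent. We obtain two-sided pointwise bounds with a prescribed blowup rate, and for each rate the range of dimensions is optimal up to the endpoint. The result includes the 3D cubic equation, the line, and the slightly supercritical powers for which self-similar blowup is known to be stable.

The solutions follow an infinite cascade of collapse and fragmentation for the Euler equation with negative pressure. Since this regime is violently unstable, we solve the linearized equation as a space-time problem, by unique continuation, propagation along rays, and a generic choice of the amplitude.
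\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting and background}
This paper is about the focusing equation
\begin{equation}
i\pa_t u+\Delta u+|u|^{p-1}u=0,\qquad x\in\RR^d,\quad d\ge1, \tag{NLS}\label{NLS}
\end{equation}
in the whole mass-supercritical range
\[ s_c:=\frac d2-\frac2{p-1}>0 .\]
We place the blowup time at $t=0$. The \emph{blowup set} of a solution on $[-T,0)$ is the set of $x_0$ such that $u$ is unbounded in every neighborhood of $(0,x_0)$.

The best understood singularity in this range is self-similar collapse at one point. For $0<s_c\ll1$, Merle-Rapha\"el-Szeftel \cite{MRS1} found an open set of data with the self-similar rate, Bahri-Martel-Rapha\"el \cite{BMR} constructed the profiles, and Li \cite{Li} completed the proof of their asymptotic stability for $d\le10$. Profiles for the 3D cubic equation were obtained with computer assistance in \cite{DF,DS}. A second regime, in which a ring shrinks to a point, was constructed in \cite{MRS2}. These results are steps towards a description of all finite-energy singularities, and the first question in such a description is what the blowup set can be.

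\medskip
\noindent\textit{Geometry of blowup sets.}
When $s_c=0$, every finite set is a blowup set \cite{Me}, and Merle-Rapha\"el \cite{MR} conjectured that an $H^1$ solution always concentrates at finitely many points; see \cite{MD} for recent work on this conjecture. When $s_c>0$, infinite blowup sets have been produced by using a symmetry to reduce the equation to a mass-critical one in lower dimension. This gives spheres for $p=5$ \cite{Ra,RS} and circles for the 3D cubic equation \cite{HR,Zwi}. The reduction requires $d\ge2$ and $s_c\ge\frac12$, and yields sets of integer dimension.

Arbitrary compact blowup sets are known for the 1D wave equation \cite{KV} and for Schr\"odinger equations with a nonlinear source \cite{CHM}. Those constructions perturb the blowup of an ODE. For \eqref{NLS} the corresponding ODE conserves $|u|$, so a singularity can only form by transport of mass.

We show that transport alone produces fractal blowup sets as soon as $s_c>0$.

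\subsection{Main results}
A Cantor set is a nonempty compact, perfect and totally disconnected set.

\begin{theorem}[Blowup on Cantor sets]\label{thm1}
Let $d\ge1$, $p>1+\frac4d$ and $0\le\fd<2s_c$. There is a Cantor set $K\subset\RR^d$ of Hausdorff dimension $\fd$ such that, for every integer $m\ge1$, \eqref{NLS} has a solution $u\in C([-T,0),H^m\cap L^\infty)$, for some $T>0$, whose blowup set is exactly $K$.
\end{theorem}

This follows from a more precise statement, in which the rate is prescribed.

\begin{theorem}[Prescribed rate]\label{thm2}
Let $d\ge1$, $p>1+\frac4d$ and
\[ \frac2{p-1}<\gamma<\frac d2,\qquad 0\le\fd<d-2\gamma,\qquad a=\frac{(p-1)\gamma}{2+(p-1)\gamma}. \]
There is a self-similar Cantor set $K_*$ with $\dim_HK_*>\fd$ and the following property. For every nonempty compact $K\subset K_*$ and every integer $m\ge1$, there are $T>0$ and a solution $u\in C([-T,0),H^m\cap L^\infty)$ of \eqref{NLS} such that:
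\begin{enumerate}
\item $u$ is bounded on $\{\dist(x,K)\ge1\}$, and
\begin{equation}\label{rate}
|u(t,x)|\sim\big(|t|^{1-a}+\dist(x,K)\big)^{-\gamma}\qquad\text{for }\dist(x,K)\le1 .
\end{equation}
\item As $t\to0$, $u(t)$ converges in $L^2(\RR^d)$ and in $C^m_{loc}(\RR^d\setminus K)$.
\item For every ball $B$ centered on $K$, the critical norm $\|u(t)\|_{L^{d(p-1)/2}(B)}$ tends to infinity. If $s_c\le1$, so does $\|\nabla u(t)\|_{L^2(B)}$.
\end{enumerate}
\end{theorem}

\noindent\textit{Comments on Theorem \ref{thm1} and Theorem \ref{thm2}.}

\medskip
\noindent\textit{1. Sharpness.}
The lower bound in \eqref{rate} and mass conservation imply that the $\epsilon$-neighborhood of $K$ has measure $O(\epsilon^{2\gamma})$. So $K$ has upper box dimension at most $d-2\gamma$, and the range of $\fd$ is optimal up to the endpoint. The limit $\gamma\to\frac2{p-1}$ is the self-similar rate, and there $d-2\gamma\to2s_c$. Thus no finiteness statement like the Merle-Rapha\"el conjecture holds for any $s_c>0$, even at rates arbitrarily close to the self-similar one. We do not treat the endpoint $\fd=2s_c$, and we do not claim that $2s_c$ bounds the dimension of every blowup set. We expect our solutions to be highly unstable, unlike those of \cite{Li}.

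\medskip
\noindent\textit{2. Collapse and fragmentation.}
At leading order, $u$ is described by the Euler equation with negative pressure. Collapse at one point in this quasi-classical regime was predicted formally by Zakharov-Kuznetsov \cite{ZK}. (For the defocusing equation, where the Euler system is hyperbolic, a hydrodynamic route to blowup was established in \cite{MRRS}.) We stop such a collapse shortly before it is complete. Its core is then almost constant on a region much wider than the length $|u|^{-(p-1)/2}$ at which dispersion matters. So many smaller collapses fit inside it, and the process can be repeated.

\medskip
\noindent\textit{3. The linearized equation.}
Modulational instability amplifies errors like $\exp(c|t|^{1-2a})$ in both time directions. For this reason the usual justification of focusing WKB expansions is limited to analytic data and short times \cite{Ge,Th}. We prescribe no Cauchy data. Instead we prove an a priori estimate for compactly supported functions and use duality, as in the solvability theory for operators of principal type \cite[Chapter 26]{Ho}.

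Low frequencies are elliptic in space-time and are controlled by unique continuation. Higher frequencies travel along rays, some of which may be trapped. The key point is that no trapped ray connects two generations of the cascade. This comes from the monotonicity of the scaling generator along rays, a classical counterpart of the Virial commutator used in \cite{Li}. It has the right sign because $s_c>0$. The trapped waves of each generation then form a finite-dimensional problem, whose resonances we avoid by varying one parameter, as Malchiodi-Montenegro \cite{MM} did for elliptic concentration problems. No spectral assumption or numerical input is used.

\subsection{Structure of the paper}
Section \ref{sec2} collects the properties of self-similar Euler flows and an elliptic solvability lemma, with two proofs postponed to the appendices. We build the approximate solution in Section \ref{sec3}, prove the linear estimate in Section \ref{sec4}, and conclude in Section \ref{sec5}.

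\subsection{Notations}
\begin{itemize}
\item $A\lesssim B$ stands for $A\le CB$, and $A\sim B$ for $A\lesssim B\lesssim A$. Also $\la x\ra=(1+|x|^2)^{1/2}$ and $D=-i\pa$.
\item $z=(t,x)$ is a point of space-time, with dual variable $\zeta=(\omega,k)$.
\item In any dimension, $\chi$ is a smooth radial nonincreasing function, equal to $1$ on $\{|\cdot|\le1\}$ and to $0$ on $\{|\cdot|\ge2\}$.
\item $b^w$ is the Weyl quantization of $b$. We use the standard composition formula, $L^2$ boundedness and sharp G\aa rding inequality from \cite[Sections 18.5--18.6]{Ho} and \cite[Chapter 4]{Zw}.
\end{itemize}
We fix $d,p,\gamma,\fd,a$ as in Theorem \ref{thm2}, and set
\[ \sigma=\frac{p-1}2,\qquad\beta_*=\frac2{2+\sigma d}. \]
Then $\gamma=\frac a{\sigma(1-a)}$, and the assumption on $\gamma$ reads $\frac12<a<1-\beta_*$.

\section{Preliminaries on the hydrodynamic limit}\label{sec2}

\subsection{Self-similar Euler flows}
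We work with
\begin{equation}\label{NLSh}
i\hbar\pa_tu+\hbar^2\Delta u+|u|^{2\sigma}u=0,\qquad\hbar\in[1,2].
\end{equation}
If $u$ solves \eqref{NLSh}, then $\hbar^{-1/\sigma}u(t/\hbar,x)$ solves \eqref{NLS}. So it suffices to prove Theorem \ref{thm2} for one value of $\hbar$. For $u=\sqrt\rho\,e^{i\phi/\hbar}$, \eqref{NLSh} becomes
\begin{equation}\label{Madelung}
\pa_t\phi+|\nabla\phi|^2-\rho^\sigma=\hbar^2\frac{\Delta\sqrt\rho}{\sqrt\rho},\qquad(\pa_t+2\nabla\phi\cdot\nabla)\log\rho+2\Delta\phi=0 .
\end{equation}
Drop the $\hbar^2$ term and put $v=2\nabla\phi$ and $V=2\sigma\rho^\sigma=2\sigma(\pa_t\phi+|\nabla\phi|^2)$. We get the Euler equation
\begin{equation}\label{Euler}
\mathcal E(\phi):=(\pa_t+v\cdot\nabla)(\pa_t\phi+|\nabla\phi|^2)+V\Delta\phi=0,\qquad V>0 .
\end{equation}
It is elliptic in space-time, with symbol $(\omega+v\cdot k)^2+V|k|^2$. It is invariant under the \emph{zoom} of ratios $(\lambda',\mu')$ at $x_0$,
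\begin{equation}\label{zoom}
\phi\mapsto\frac{\lambda'}{\mu'^2}\phi(\lambda't,x_0+\mu'x),
\end{equation}
which multiplies $v$ and $\sqrt V$ by $\lambda'/\mu'$. A \emph{$\beta$-zoom} is a zoom with $\mu'=\lambda'^\beta$. Potentials $\phi$ are considered up to additive constants.

\begin{lemma}[Self-similar flows]\label{lemprofile}
Let $\beta_*<\beta_0<\frac12$. There is $\theta_0>0$ such that, for $\beta\in[\beta_0,1]$, \eqref{Euler} has a smooth radial solution $\phi_\beta$ on $\{t<\theta_0|x|^{1/\beta}\}$ which is invariant under $\beta$-zooms at the origin. It depends continuously on $\beta$ in $C^\infty_{loc}$, and
\[ \phi_1=\frac t{2\sigma},\qquad V_\beta(-1,0)=1,\qquad v_\beta=-\upsilon\frac x{|t|}\ \text{ with }\ 0\le\upsilon(t,x)<\beta\ \text{ for }t<0 . \]
\end{lemma}

The proof is in Appendix \ref{appA}. The \emph{core} is the flow $\phi_c(t,x)=\phi_{\beta_0}(t-1,x)$, which is still smooth at $t=0$.

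\medskip
\underline{Rays.}
For a pair $(v,V)$, define
\begin{equation}\label{defP}
P(z,\zeta)=\Omega^2-|k|^2(|k|^2-V),\qquad\Omega=\omega+v\cdot k .
\end{equation}
This is the dispersion relation of linearized NLS. A point is \emph{characteristic} if $P=0$ and $\zeta\ne0$. At such a point $|k|^2\ge V$ and $|\Omega|\le|k|^2$. A \emph{ray} is an orbit of $\dot z=\pa_\zeta P$, $\dot\zeta=-\pa_zP$ in the characteristic set. Changing $\zeta$ to $-\zeta$ reverses its direction.

\begin{lemma}[Rays leave the core]\label{lemrays}
Let $C_0>0$ and $\mathcal U=\{t>0\}\cup\{t<0,\ |k||t|^a>C_0\}$. For every small $\delta>0$ there are $R,\eta_0>0$ with the following property. Let
\[ \mathcal K=\{\delta/4\le|z|\le R,\ t\le\delta^2\}, \]
and let $(v,V)$ be within $\eta_0$ of $(v_c,V_c)$ in $C^2(\mathcal K)$. Then each characteristic point with $\delta\le|z|\le2\delta$ and $t\le0$ is joined to $\mathcal U$ by an arc of ray lying over the interior of $\mathcal K$.
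\end{lemma}

\begin{proof}
In Steps 1 and 2 we take $(v,V)=(v_c,V_c)$.

\step{1. Rays from the center.}
We show that every forward ray issued from $z=0$ reaches $\mathcal U$ without returning to $z=0$. Since $\dot t=2\Omega$, this is clear if $\Omega>0$ initially.

Assume $\Omega\le0$. Shift time so that the flow is $\phi_\beta$, $\beta=\beta_0$, and the ray starts at $(-1,0)$. By symmetry, $x=\varrho e$ and $k=-|k|e$ for a fixed unit vector $e$. When $\varrho=0$ we have $\dot\varrho=(4|k|^2-2V)|k|>0$. Hence $x\cdot k\le0$ along the forward ray. Consider the scaling generator
\[ I=t\omega+\beta x\cdot k=-|t|\Omega+(\beta-\upsilon)x\cdot k\le-|t|\Omega . \]
Under the dilations $(t,x,\omega,k)\mapsto(st,s^\beta x,s^{-1}\omega,s^{-\beta}k)$ that it generates, $\Omega^2+V|k|^2$ has degree $-2$ and $|k|^4$ has degree $-4\beta$. Therefore, on $P=0$,
\[ \dot I=(2-4\beta)|k|^4>0 . \]
Initially $I\ge0$. So $\Omega<0$ afterwards, $t$ decreases, and
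\[ \frac{dI}{d|t|}=(1-2\beta)\frac{|k|^4}{|\Omega|}\ge(1-2\beta)|\Omega|\ge(1-2\beta)\frac I{|t|}. \]
After an initial arc, this gives $|k|^2\ge|\Omega|\ge c|t|^{-2\beta}$. In particular $|k|^2/|\Omega|$ is bounded on bounded time intervals, so $|dk/dt|\lesssim1+|k|$ there and the ray continues to $t=-\infty$. Since $\beta<\frac12<a$, it enters $\mathcal U$.

\step{2. Rays from the shell.}
Divide the Hamilton field by $|k|^3$. Over a compact set, rays then satisfy
\begin{equation}\label{rayeq}
\dot t=\frac{2\Omega}{|k|^3},\qquad\dot x=v\dot t-\Big(4-\frac{2V}{|k|^2}\Big)\frac k{|k|},\qquad\dot\zeta=O(1).
\end{equation}
Thus $|\dot z|\sim1$ and $\ddot z=O(1)$ uniformly in $\zeta$. Hence $|z|^2$ is uniformly convex along rays in a fixed ball $\{|z|\le\delta_1\}$. Let $\delta\le\delta_1/4$, and orient the ray through the given point so that $|z|$ is initially nondecreasing. Then $|z|$ increases until it equals $\delta_1$.

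Suppose $|k|\ge k_1$, with $k_1$ large and independent of $\delta$. On this arc $t$ is monotone and varies by at least $c/|k|$. Either the arc enters $\{t>0\}$, or one of its endpoints has $t\le-c/|k|$. In the second case that endpoint is in $\mathcal U$, because $a<1$.

If $|k|\le k_1$ and $\delta$ is small, the ray is close to a ray of Step 1. By compactness it reaches $\mathcal U$ inside $\{\delta\le|z|<R\}$ for some $R$. In all cases, an arc entering $\{t>0\}$ can be stopped before $t=\delta^2$.

\step{3. Perturbation.}
Fix $\delta$. Suppose $|k|\ge k_2(\delta)$ is large and the point is not in $\mathcal U$. Then $|t|\le(C_0/|k|)^{1/a}\ll\delta/|k|$. By \eqref{rayeq}, which also holds for $(v,V)$, the ray reaches $\{t>0\}$ within distance $\delta/2$. For $|k|\le k_2$ we have a compact set of initial points, and the conclusion of Step 2 is an open condition on the point and on $(v,V)$.
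\end{proof}

\subsection{Elliptic solvability with a free final time}
Let $K\subset\RR^d$ be compact and $\cD=\RR^{1+d}\setminus(\{0\}\times K)$. Let $\tau,r$ be smooth positive functions on $\cD$, to be thought of as local scales of time and length. Put $\tilde\nabla=(\tau\pa_t,r\nabla_x)$. We write $f\in S(m)$ if $|\tilde\nabla^jf|\le C_jm$ for all $j\ge0$. The pair $(\tau,r)$ is \emph{admissible} if:
\begin{itemize}
\item[(S1)] the metric $\tau^{-2}dt^2+r^{-2}dx^2$ is complete, and $t/\tau,\ \tilde\nabla\log\tau,\ \tilde\nabla\log r\in S(1)$;
\item[(S2)] each point with $t\le0$ is joined to $\{t=0\}$ by a path in $\cD\cap\{t\le0\}$ of uniformly bounded length.
\end{itemize}
Let $\cD_\theta=\{z\in\cD:t<\theta\tau\}$. In the next lemma, balls and norms refer to the metric in (S1).

\begin{lemma}\label{lemell}
Let $(\tau,r)$ be admissible and $\theta>0$ small. Let $\cP$ be a uniformly elliptic second-order operator in $\tilde\nabla$ on $\cD_{4\theta}$, with real coefficients in $S(1)$.
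\begin{enumerate}
\item There is $R>1$ with the following property. For $z\in\cD_{3\theta}$ let $B_z=B(z,1/R)$ and $\tilde B_z=B(z,R)\cap\cD_{4\theta}$. Then, for all $\epsilon>0$ and smooth $w$,
\[ \|w\|_{H^1(B_z)}\le\epsilon\|w\|_{L^2(\tilde B_z)}+C_\epsilon\big(\|\cP w\|_{H^{-1}(\tilde B_z)}+\|w\|_{L^2(\tilde B_z\setminus\cD_{3\theta})}\big). \]
This only uses the assumptions on $\cP$ in $\tilde B_z$.
\item For $f\in C^{0,1/2}(\cD_{4\theta})$ there is $\psi$ such that $\cP\psi=f$ on $\cD_\theta$ and $\|\psi\|_{C^{2,1/2}(\cD_{4\theta})}\lesssim\|f\|_{C^{0,1/2}(\cD_{4\theta})}$. If $f\in S(1)$, then $\psi\in S(1)$.
\end{enumerate}
The constants depend only on $\theta$ and on the constants in the assumptions.
\end{lemma}

The proof is in Appendix \ref{appB}. There is no sign condition on the lower-order terms. So we may conjugate $\cP$ by any weight $\tau^ir^j$, and (2) also gives solutions in $S(\tau^ir^j)$ for sources in that class.

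\section{Construction of the approximate solution}\label{sec3}

\subsection{The Euler cascade}
Given $\lambda\in(0,1)$, set $\mu=\lambda^{1-a}$ and $\Lambda_n=\lambda^{-an}$. The \emph{variables of level $n$} are those given by the zoom $(\lambda^n,\mu^n)$. When we use them, the letters $t,x,\tau,v,V$ stand for $t/\lambda^n$, $x/\mu^n$, $\tau/\lambda^n$, $v/\Lambda_n$, $V/\Lambda_n^2$.

\begin{proposition}[Euler cascade]\label{propEuler}
There are $\lambda\in(0,1)$ and a Cantor set $K_*\subset\{|x|\le\frac12\}$, which is a finite disjoint union of translates of $\mu K_*$, with $\dim_HK_*>\fd$ and the following property. For every nonempty compact $K\subset K_*$ there are an admissible pair $(\tau,r)$, a small $\theta>0$ and a solution $\phi^0$ of \eqref{Euler} on $\cD_{4\theta}$ such that:
\begin{enumerate}
\item $v^0\in S(r/\tau)$, $V^0\in S(r^2/\tau^2)$, $V^0\sim r^2/\tau^2$ and $r\lesssim\tau^{1-a}$. Both $\tau$ and $r$ tend to infinity with $|z|$. On bounded sets,
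\begin{equation}\label{scales}
r\sim\tau^{1-a}\sim|t|^{1-a}+\dist(x,K).
\end{equation}
\item There are cutoffs $\Theta_n$, $n\ge0$, which satisfy the following in the variables of level $n$, uniformly in $n$. They are bounded in $C_b^\infty$, equal to $1$ for small $\tau$ and to $0$ for large $\tau$. For every $C$ there is $C'$ such that each characteristic point of $(v^0,V^0)$ with $z\in\supp\nabla\Theta_n$, $t\le0$, $|k|\le C$ is joined to
\[ \{t\ge1/C'\}\cup\{t<0,\ |k||t|^a\ge C\} \]
by an arc of ray of parameter length at most $C'$, contained in $\{z\in\cD_\theta,\ \tau\ge1/C',\ |\zeta|\le C'\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\beta_0\in(\beta_*,1-a)$, $\lambda_0>0$ and points $y_1,\dots,y_q\in\RR^d$ such that the balls of radius $2\lambda_0$ centered at $(0,y_i)$ are disjoint and contained in $\{|z|<\frac12\}$, and
\begin{equation}\label{dim}
\frac{\log q}{\log(1/\lambda_0)}\Big(1-\frac a{1-a}\cdot\frac{\beta_0}{1-\beta_0}\Big)>\fd .
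\end{equation}
This is possible: the first factor can be made close to $d$, and the second equals $1-2\gamma/d$ at $\beta_0=\beta_*$. We shall next choose $\eta$ small, and finally $J$ and $L$ large. In Steps 1--3, the constants in all estimates are independent of $\eta,J,L$ and $K$.

\step{1. Gluing.}
We glue triples $(\phi,\tau,r)$. A zoom acts on $\phi$ by \eqref{zoom} and divides $\tau,r$ by $\lambda',\mu'$. Let $|z|_\beta$ be the number $s>0$ with $|(t/s,x/s^\beta)|=1$. The model
\[ M_\beta=(\phi_\beta,|z|_\beta,|z|_\beta^\beta) \]
is invariant under $\beta$-zooms. The model $M_c$ has potential $\phi_c$, and its scales are those of $M_{\beta_0}+\chi(2z)(M_1-M_{\beta_0})$. Scales are defined on all of $\cD$. Potentials are only considered on $\cD_{4\theta}$, with $\theta$ small enough that all the models are defined there.

Suppose a triple equals $M$ on the unit ball. To \emph{switch} to $M'$ is to replace it there by $M+\chi(2z)(M'-M)$. We only switch when the two potentials, after adjusting a constant, differ by $O(\eta)$ in $C^3$ on $\{\frac12\le|z|\le1\}\cap\cD_{4\theta}$. A switch to $M_\beta$ is always followed by the $\beta$-zoom with $\mu'=\frac12$, so that the triple equals $M_\beta$ on the new unit ball.

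We start from $M_c$, the core of generation $0$. In each core we perform the following cycle.
\begin{itemize}
\item[(a)] \emph{Flattening.} Make the $1$-zoom with $\lambda'=\eta$. The potential is now $\phi_1+O(\eta)$. Switch to $M_1$.
\item[(b)] \emph{Fragmentation.} Select a nonempty subset of the $y_i$. Keep the potential. Replace $\tau=r$ by a function which equals $|z|$ for $|z|\ge\frac12$, equals $|z-(0,y_i)|$ within distance $\lambda_0$ of each selected point, and is smooth and positive elsewhere. We fix one such function for each subset. Make the $1$-zoom with $\lambda'=\lambda_0$ at each selected point. Do this $J$ times in succession.
\item[(c)] \emph{Onset of collapse.} In each resulting ball, switch along a finite decreasing sequence of values of $\beta$ from $1$ to $\beta_0$. The sequence depends only on $\eta$ and exists by Lemma \ref{lemprofile}.
\item[(d)] \emph{Collapse.} Make the $\beta_0$-zoom with $\lambda'=1/L$.
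\item[(e)] \emph{New core.} Switch to the $\beta_0$-zoom of $M_c$ with $\lambda'=1/\eta$, whose potential is $\phi_{\beta_0}(t-\eta,x)$. Then make the $\beta_0$-zoom with $\lambda'=\eta$. These are the coordinates of a core of the next generation.
\end{itemize}
The total ratios of a cycle are
\[ \lambda=c_1\lambda_0^JL^{-1},\qquad\mu=c_2\lambda_0^JL^{-\beta_0}, \]
with $c_1,c_2$ independent of $J,L$. For $J$ large, we determine $L>1$ by the condition $\mu=\lambda^{1-a}$.

If all points are always selected, the cores shrink to a self-similar set $K_*$, made of $q^J$ disjoint translates of $\mu K_*$. For a compact $K\subset K_*$, select exactly the balls which meet $\{0\}\times K$. The cores then shrink to $\{0\}\times K$, and we obtain a triple $(\phi^{gl},\tau,r)$. In the coordinates of any core it equals $M_c$ on $\{\eta\le|z|\le\frac12\eta^{-\beta_0}\}$.

Up to zooms, $\cD$ is covered by fixed annuli and perforated balls, on neighborhoods of which $\tau\sim r\sim1$ with uniformly bounded derivatives. The lower half of each of these sets is connected and meets $\{t=0\}$. Hence $(\tau,r)$ is admissible. Also $v^{gl}\in S(r/\tau)$, $V^{gl}\in S(r^2/\tau^2)$ and $V^{gl}\sim r^2/\tau^2$. Errors come only from the switches, so
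\[ \|\tau^3r^{-2}\mathcal E(\phi^{gl})\|_{C^{0,1/2}(\cD_{4\theta})}\lesssim\eta . \]

A $\beta$-zoom changes the value of $\log(r\tau^{a-1})$ on the unit sphere, measured in the original variables, by $(1-a-\beta)\log(1/\lambda')$. During a cycle $\beta$ is nonincreasing and these changes add up to zero. So all partial sums are nonpositive. Outside the first unit ball, $r=\tau^{\beta_0}\le\tau^{1-a}$. Therefore $r\lesssim\tau^{1-a}$ everywhere.

\step{2. Correction.}
Put $\phi^0=\phi^{gl}+r^2\tau^{-1}\psi$. Then $\tau^3r^{-2}\mathcal E(\phi^0)=e+\cP\psi+\cN(\psi)$, where $e=O(\eta)$ and $\cP$ is as in Lemma \ref{lemell}. The term $\cN$ is a polynomial in $\psi,\tilde\nabla\psi,\tilde\nabla^2\psi$ with coefficients in $S(1)$, vanishing to second order.

Let $\psi_0=0$. Let $\psi_{j+1}-\psi_j$ be given by Lemma \ref{lemell} (2), with source $-e$ if $j=0$ and $\cN(\psi_{j-1})-\cN(\psi_j)$ if $j\ge1$. For small $\eta$ the differences decay geometrically. The limit satisfies $\|\psi\|_{C^{2,1/2}}\lesssim\eta$, and $\phi^0$ solves \eqref{Euler} on $\cD_\theta$. Interior Schauder estimates give $\psi\in S(1)$ on $\cD_{\theta/2}$. By interpolation, $\|\psi\|_{C^3(\cD_{\theta/2})}\to0$ as $\eta\to0$. We now replace $\theta$ by $\theta/8$.

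\step{3. Rays.}
Since $|t|\lesssim\tau$ and $r\lesssim\tau^{1-a}$, for $t<0$ we have
\[ |v^0|+|t\pa_tv^0|\lesssim|t|^{-a},\qquad V^0+|t\pa_tV^0|\lesssim|t|^{-2a}, \]
in the variables of any level. Where $|k||t|^a$ is large, a ray therefore has $|\omega|/|k|^2$ and $|\Omega|/|k|^2$ close to $1$, and
\[ \frac{d\omega}{dt}=-\pa_tv^0\cdot k-\frac{|k|^2\pa_tV^0}{2\Omega},\qquad\text{so that}\qquad\Big|\frac d{dt}\sqrt{|\omega|}\Big|\lesssim|t|^{-a-1}. \]
Integrating, we find $C_0$ with the following property. If $t<0$ and $|k||t|^a\ge C_0$ at one point of a ray, then the ray continues to $t=-\infty$, and $|k|$ changes by a factor at most $2$ on the way.

Apply Lemma \ref{lemrays} with this $C_0$, taking $\delta$ so small that $\mathcal K\subset\cD_\theta$ for the scales of $M_c$. By Step 2 we can fix $\eta\le\delta/4$ so small that $(v^0,V^0)$ is within $\eta_0$ of $(v_c,V_c)$ in $C^2(\mathcal K)$, in the coordinates of every core. Let $\Theta_n$ be the sum of the functions $\chi(z/\delta)$, written in the coordinates of each core of generation $n$. These coordinates are translates of the variables of level $n$.

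The restrictions of $(v^0,V^0)$ to $\mathcal K$ in the various cores form a precompact family in $C^2$. So, for $|k|\le C$, the arcs of Lemma \ref{lemrays} have uniformly bounded length and can be taken to end in a fixed compact subset of $\mathcal U$. We continue those ending in $\{t<0\}$ backward in time until $|k||t|^a\ge C$. This proves the statement on rays in (2).

\step{4. Dimension.}
As $J\to\infty$, the condition $\mu=\lambda^{1-a}$ gives
\[ (1-a-\beta_0)\log L=aJ\log(1/\lambda_0)+O(1). \]
Thus $\dim_HK_*=J\log q/\log(1/\mu)$ converges to the left side of \eqref{dim}. Fix $J$ so that it exceeds $\fd$. From now on constants may depend on all these parameters.

Between the cores of generations $n$ and $n+1$, we have $\tau\sim\lambda^n$ and $r\sim\mu^n$. The distance to $\{0\}\times K$ in the variables of level $n$ is comparable to $1$ there, because every core contains a point of $\{0\}\times K$. This gives \eqref{scales} and the support properties of $\Theta_n$.
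\end{proof}

\subsection{Dispersive corrections}
Fix $K$, and define the weights
\[ \bc=1+\tau^{-a},\qquad\bmm=\bc+\la x\ra . \]
Since $a>\frac12$, we have $|\pa_x^\alpha\bc|\lesssim\bc^{1+|\alpha|}$ and $|\pa_t\bc|\lesssim\bc^3$.

\begin{proposition}\label{propWKB}
For $\hbar\in[1,2]$ there is a smooth function $U=Ae^{i\phi/\hbar}$ on $\cD_{4\theta}$, with $A>0$ and $\phi$ real, which has the following properties. Put
\[ v=2\nabla\phi,\qquad V=2\sigma A^{2\sigma},\qquad W=A^{2\sigma}-\pa_t\phi-|\nabla\phi|^2 . \]
\begin{enumerate}
\item On bounded sets $A\sim\tau^{-a/\sigma}$, and uniformly in $\hbar$,
\begin{equation}\label{coeff}
v-v^0,\ \pa_\hbar v\in S(\tau r^{-3}),\qquad V-V^0,\ W,\ \pa_\hbar V,\ \pa_\hbar W\in S(r^{-2}).
\end{equation}
For $|z|\ge2$, the functions $\log(\la x\ra^dA)$ and $\phi$ are bounded with all derivatives.
\item The error $\Psi=i\hbar\pa_tU+\hbar^2\Delta U+|U|^{2\sigma}U$ satisfies $|\pa_x^\alpha\Psi|\lesssim_{\alpha,j}\bmm^{-j}$ for $-1\le t\le0$ and all $\alpha,j$.
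\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathbf h=\tau/r^2$, which is comparable to $\tau^{2a-1}$ near $K$. Let $\rho^0=(V^0/2\sigma)^{1/\sigma}$ and $\mathsf D_0=\pa_t+v^0\cdot\nabla$. In \eqref{Madelung} we substitute the formal series
\[ \phi=\sum_{j\ge0}\hbar^{2j}\phi^j,\quad\log\frac\rho{\rho^0}=\sum_{j\ge1}\hbar^{2j}n^j,\qquad\phi^j\in S(r^2\tau^{-1}\mathbf h^{2j}),\quad n^j\in S(\mathbf h^{2j})\quad(j\ge1). \]
The equations at order $j\ge1$ are
\[ \mathsf D_0\phi^j-\tfrac12V^0n^j=f^j,\qquad\mathsf D_0n^j+2\nabla\log\rho^0\cdot\nabla\phi^j+2\Delta\phi^j=g^j . \]
The sources depend on earlier terms only. Since $r^{-2}=r^2\tau^{-2}\mathbf h^2$, they satisfy $f^j\in S(r^2\tau^{-2}\mathbf h^{2j})$ and $g^j\in S(\tau^{-1}\mathbf h^{2j})$. Define $n^j$ by the first equation. The second is then an elliptic equation for $\phi^j$, which we solve on $\cD_\theta$ by the weighted form of Lemma \ref{lemell} (2).

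We sum the series by Borel's method, multiplying the terms of index $j\ge1$ by $\chi(\tau/\epsilon_j)$, where $\epsilon_j\to0$ fast enough and independently of $\hbar$. Near $K$ this gives (1), and an error in $S(\tau^j)$ on $\cD_\theta$ for all $j$.

At spatial infinity we use a nonvanishing tail, as in \cite{CN}. Starting from $U_0=\la x\ra^{-d}$, define, for $|t|\le2$ and $|x|$ large depending on $j$,
\[ U_{j+1}=\la x\ra^{-d}+\frac i\hbar\int_0^t\big(\hbar^2\Delta U_j+|U_j|^{2\sigma}U_j\big)dt' . \]
Since $2\sigma d>2$, the difference $U_{j+1}-U_j$ is a symbol in $x$ of order $-d-2j-2$. Asymptotic summation gives a symbol $U_\infty$ with $|\la x\ra^dU_\infty-1|\le\frac12$ which solves \eqref{NLSh} up to a Schwartz function. We extend it to all times by replacing $t$ with $t\chi(t)$. Finally, we interpolate between the two amplitudes, and between the two phases, with the cutoff $\chi(z)$.
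\end{proof}

\section{Linear solvability by a propagation argument}\label{sec4}

After conjugation by $e^{i\phi/\hbar}$, the linearization of \eqref{NLSh} at $U$ is
\begin{equation}\label{defL}
\cL w=i\hbar\mathsf Dw+\hbar^2\Delta w+Ww+V\Re w,\qquad\mathsf D=\pa_t+v\cdot\nabla+\tfrac12\dv v .
\end{equation}
It is symmetric for the real $L^2$ product in space-time. We extend it to $\cD$ by multiplying $v,V,W$, and likewise $v^0,V^0$, by a nonnegative function of $t/\tau$ equal to $1$ on $\cD_{2\theta}$ and to $0$ outside $\cD_{3\theta}$.

For $0<T\le1$ and an integer $N\ge0$, let
\[ \|g\|_N^2=\sum_{|\alpha|\le N}\|\bc^{N-|\alpha|}\pa_x^\alpha g\|^2_{L^2((-T,0)\times\RR^d)}, \]
and let $\|\cdot\|_{-N}$ be the dual norm. We write $\|g(t)\|_{\pm N}$ for the same norms at a fixed time.

\begin{proposition}[A priori estimate]\label{proplin}
Let $N\ge1$ and $\ell=d+8$. For almost every $\hbar\in[1,2]$ and every $\epsilon>0$, if $T$ is small enough, then
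\[ \|\bc^{-\ell}w\|_{-N}\le\epsilon\|\cL w\|_{-N}\qquad\text{for all }w\in C_c^\infty((-T,0)\times\RR^d). \]
\end{proposition}

\begin{proof}
Extend $w$ by zero, and put
\[ f=\cL w,\qquad M=N+\ell+2,\qquad\cR=\|f\|_{-N}+\|w\|_{-M}. \]
All constants below are independent of $w$ and $T$.

\step{1. High frequencies.}
We claim that, for some $C_1$, the multiplier $\Pi=1-\chi(|t|^aD_x/C_1)$ satisfies
\begin{equation}\label{high}
\|\Pi w\|_{L^2((-s_0,0),H^{-N})}\lesssim s_0^{1/4}\cR\qquad\text{for all }s_0>0 .
\end{equation}
In this step we take $\hbar=1$, which only affects notation.

\textit{(i) Symbols.} Put $s=|t|\le1$ and $\kappa=s^{-a}$. We write $b\in\cS(m)$ if
\[ |\pa_t^j\pa_x^\alpha\pa_k^{\alpha'}b|\lesssim m\,s^{-j}(s\kappa)^{-|\alpha|}(\kappa+|k|)^{-|\alpha'|}. \]
After rescaling $x$ by $s\kappa$, this is the usual semiclassical class with parameter $s^{2a-1}$. Each order in the calculus gains the factor $\fh=(s\kappa)^{-1}(\kappa+|k|)^{-1}$, and
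\begin{equation}\label{gain}
\fh\le s^\nu(\kappa+|k|)^{-2\nu},\qquad\nu=\tfrac13(2a-1).
\end{equation}
We have $v\in\cS(\kappa)$ and $V,W\in\cS(\kappa^2)$. Since $\bc\lesssim\kappa$, we also have $\|(\kappa+|D_x|)^{-j}g\|_{L^2}\lesssim\|g(t)\|_{-j}$. In particular, an operator with symbol in $\cS(\fh^\infty)$ maps $w(t)$ to a function of $L^2$ norm $O(s^\infty)\|w(t)\|_{-M}$.

\textit{(ii) Decoupling.} We remove $\bar w$ by the standard decoupling procedure \cite{Ta}. The equation is $i\pa_tw+\cH w+\frac V2\bar w=f$, where $\cH$ has Weyl symbol $-E+W+\frac V2$ and $E=|k|^2+v\cdot k$. For $B=b^w$ and $Z=w+B\bar w$,
\[ i\pa_tZ+\big(\cH-B\tfrac V2\big)Z=f-B\bar f+\big(i\pa_tB+\cH B+B\bar\cH-B\tfrac V2B-\tfrac V2\big)\bar w, \]
where $\bar\cH g=\overline{\cH\bar g}$. The principal symbol of the last bracket is
\[ (2W+V-2|k|^2)b-\tfrac V2(1+b^2). \]
For $|k|\ge C\kappa$ it has a real zero $b$ of size $O(\kappa^2/|k|^2)$, at which its $b$-derivative is comparable to $|k|^2$. All other terms, including $\pa_tb$, gain at least a factor $\fh$. By successive corrections and asymptotic summation, we find $b\in\cS(\kappa^2(\kappa+|k|)^{-2})$, real modulo a gain of $\fh$, such that the symbol of the bracket is in $\cS(\fh^\infty)$ on $\{|k|\ge2C\kappa\}$. The operator $B\frac V2-\cH$ has symbol $E+e_1+ie_2$, with real $e_1\in\cS(\kappa^2)$ and $e_2\in\cS(\kappa^2\fh)$.

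\textit{(iii) Energy estimate.} Let $\mathsf X=\pa_t+\{E+e_1,\cdot\}$. For $|k|\gg\kappa$ we have $E\sim|k|^2$ and
\[ |\mathsf X\log E|+|e_2|\lesssim\frac\kappa{s|k|},\qquad\mathsf X\log s=-\frac1s,\qquad\mathsf X\log\kappa=\frac as . \]
Fix $j_*$ with $N+j_*\nu\ge M+1$. For $0\le j\le j_*$ put
\[ q_j=s^{1/4}E^{-(N+j\nu)/2}\Big(1-\chi\Big(\frac{4^jE}{C_*\kappa^2}\Big)\Big). \]
If $C_*$ is large, then $\mathsf X(E/\kappa^2)\le0$ on the supports, and the factor $s^{1/4}$ gives $\mathsf Xq_j^2+2e_2q_j^2\le0$.

This expression is the leading symbol in $\frac d{dt}\|q_j^wZ\|_{L^2}^2$. It belongs to $\cS(m_j^2/s)$, where $m_j=s^{1/4}(\kappa+|k|)^{-N-j\nu}$. The remainders are of size $m_j^2(|k|^2\fh^3+\kappa^2\fh^2+\fh^2/s)\lesssim m_j^2\fh/s$. Modulo $\cS(\fh^\infty)$ they are supported in $\supp q_j$, where $q_{j+1}$ is elliptic. By the sharp G\aa rding inequality and \eqref{gain},
\[ \frac d{dt}\|q_j^wZ\|_{L^2}^2\le C\big(\|q_j^wZ\|_{L^2}\cR(t)+s^{\nu-1}\|q_{j+1}^wZ\|_{L^2}^2+\cR(t)^2\big), \]
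where $\cR(t)=\|f(t)\|_{-N}+\|w(t)\|_{-M}$. Moreover $s^{-1/2}\|q_{j_*}^wZ\|_{L^2}\lesssim\cR(t)$, and $Z=0$ at $t=-T$. Downward induction on $j$ gives $\sup_t\|q_0^wZ\|_{L^2}\lesssim\cR$.

So $Z$ and $\bar Z$ are bounded by $s^{-1/4}\cR$ in $H^{-N}$, microlocally in $\{|k|\gg\kappa\}$. There the operator on the left of $(1-B\bar B)w=Z-B\bar Z$ is elliptic. Hence
\[ \|\Pi w(t)\|_{H^{-N}}\lesssim s^{-1/4}\cR+s\|w(t)\|_{-M}, \]
and \eqref{high} follows.

\step{2. Propagation at level $n$.}
In Steps 2--4 we use the variables of level $n$, with $W$ rescaled like $V$, unless otherwise stated. The norm $\|\cdot\|$ is always that of space-time $L^2$ for the original measure. We quantize in $z=(t,x)$ with the parameter $h=\hbar\lambda^{(2a-1)n}$, and write $\Lambda=\Lambda_n$. Then $h\ge\Lambda^{-1}$ and $h^\infty=\Lambda^{-\infty}$.

On $\{\tau\ge1/C\}$ the rescaled coefficients are bounded in $C_b^\infty$, uniformly in $n$. By \eqref{coeff}, $v-v^0$, $V-V^0$ and $W$ are $O(h)$ there. So $\Lambda^{-2}\cL$, acting on $(\Re w,\Im w)$, is a semiclassical operator with principal symbol
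\[ \mathbf L=\begin{pmatrix}V^0-|k|^2&-i\Omega\\ i\Omega&-|k|^2\end{pmatrix},\qquad\det\mathbf L=-P, \]
where $P$ is given by \eqref{defP} for $(v^0,V^0)$.

We consider symbols $b=b_n$ which are bounded in $C_b^\infty$ and supported in some
\[ \mathcal Z_C=\{|t|\le C,\ \tau\ge1/C,\ |k|\le C\}. \]
By $b^ww$ we mean $b^ww_n$, where $w_n=\chi(hD_x/C')\chi(1/(C'\tau))w$ and $C'\gg C$. In compositions with $b^w$, we likewise cut off the coefficients of $\cL$ where $\tau\ll1/C$. By duality,
\begin{equation}\label{apriori}
\|w_n\|\lesssim\Lambda^M\cR,\qquad\|b^w\Lambda^{-2}\cL w_n\|\lesssim\Lambda^{N-2}\cR .
\end{equation}
Terms of size $O(h^\infty)\cR$ will be called negligible. The choice of cutoffs, and all $O(h^\infty)$ remainders of the calculus, produce only negligible terms.

We say that a sequence of sets $E_n\subset\mathcal Z_C$ \emph{has order $j$} if there is $\delta'>0$ such that
\[ \|b^ww\|\lesssim\Lambda^{N+j}\cR \]
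for every bounded family $b$ supported in the $\delta'$-neighborhood of $E_n$. By \eqref{apriori}, only large $n$ matter. The notion is stable under finite unions, by a partition of unity, and under a fixed shift of the level. Inside any $\mathcal Z_C$ we have the following facts.
\begin{itemize}
\item[(a)] $\{t\ge1/C\}$ has order $-2$, since $w=0$ for $t\ge0$.
\item[(b)] $\{|P|\ge1/C\}$ has order $-2$, by an elliptic parametrix and \eqref{apriori}.
\item[(c)] $\{t<0,\ |k||t|^a\ge8C_1\}$ has order $-\frac14$, by \eqref{high} with $s_0\sim\lambda^n\le\Lambda^{-1}$.
\item[(d)] Suppose $E'_n$ has order $-\frac14$, and every point of $E_n$ is joined to $E_n'$ by an arc of ray in $\mathcal Z_C$ of parameter length at most $C$. Then $E_n$ has order $-\frac14$.
\end{itemize}

To prove (d), let $g$ be a cutoff with bounded support in $\zeta$, equal to $1$ near all these arcs. Composing $\Lambda^{-2}\cL$ on the left with the quantization of $-g\operatorname{adj}\mathbf L$, we get
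\[ \mathbf P=(gP)^w\,\mathrm{Id}+hR_1^w,\qquad\|\mathbf Pw_n\|\lesssim\Lambda^{N-2}\cR, \]
with a matrix symbol $R_1$ bounded in $C_b^\infty$. The flow of $gP$ is uniformly Lipschitz. So, after splitting $b$ into finitely many pieces, we may assume that the flow at one fixed parameter $s$ carries $\supp b$ into a small neighborhood of $E_n'$.

The group $e^{is\mathbf P/h}$ is bounded for bounded $s$. Egorov's theorem gives $b^we^{is\mathbf P/h}=e^{is\mathbf P/h}b_s^w+O(h^\infty)$, where, for the appropriate sign of $s$, the matrix symbol $b_s$ is supported in that neighborhood. Indeed, the principal symbol is scalar, so $R_1$ only adds terms of order zero to the transport equations for $b_s$. Therefore
\[ \|b^ww_n\|\le\|b^we^{is\mathbf P/h}w_n\|+Ch^{-1}\|\mathbf Pw_n\|\lesssim(\Lambda^{N-1/4}+\Lambda^{N-1})\cR, \]
which proves (d).

We draw two consequences. In both, the points outside a fixed neighborhood of the characteristic set are covered by (a) and (b), since $\nabla_\zeta P\neq0$ at characteristic points.
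\begin{itemize}
\item[(e)] For fixed $j\in\mathbb Z$, the set $\{z\in\supp\nabla\Theta_{n+j},\ |\zeta|\ge1/C\}\cap\mathcal Z_C$ has order $-\frac14$.
\item[(f)] There is $C_2$ such that $\{\frac12\lambda^a\le|k|\le8,\ \tau\ge C_2,\ |t|\le C\}$ has order $-\frac14$ for every $C$.
\end{itemize}
For (e), the part $t\le0$ follows from Proposition \ref{propEuler} (2) and (a)--(d). This includes a neighborhood, and (a) covers the rest.

For (f), by (a) and (c) it suffices to consider $-C''\le t\le1$, with $C''$ independent of $C$ and $C_2$. If $C_2$ is large, then $v^0,V^0$ and their derivatives are small along the rays in question. These rays are thus close to those of $\omega^2-|k|^4$, and they reach $\{t\ge1\}$ at a bounded parameter. We conclude by (a) and (d).

\step{3. Trapped frequencies.}
We claim that, for almost every $\hbar$ and every $C$,
\begin{equation}\label{trapped}
\{1/C\le\tau\le C,\ |k|\le C,\ |\zeta|\ge1/C\}\quad\text{has order }d+5 .
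\end{equation}

\textit{(i) Localization.} Take an integer $j$ large, and then $R=\Lambda_i$ with $i$ large. Put
\[ \vartheta(z)=\Theta_{n-j}-\Theta_{n+j},\qquad\vartheta'(\zeta)=\big(\chi(k/R)-\chi(Rk)\big)\chi(\omega/R^3),\qquad y=\vartheta\,\vartheta'(hD_z)w_n . \]
By (a) and (b), it suffices to prove $\|y\|\lesssim\Lambda^{N+d+5}\cR$.

The set $\supp\nabla(\vartheta\vartheta')$ has order $-\frac14$. Over $\supp\nabla\vartheta$ this is (e), and outside $\cD_\theta$ it is (a). On $\supp\vartheta\cap\cD_\theta$ the function $V^0$ is bounded below, so (b) applies where $|k|\sim1/R$ or $|\omega|\sim R^3$. The remaining part, $R\le|k|\le2R$, is covered by (f) at level $n+i$. Commuting $\cL$ with the cutoffs, we obtain
\begin{equation}\label{Ly}
\|\cL y\|\lesssim\Lambda^{N+2}\cR .
\end{equation}

\textit{(ii) Choice of $\hbar$.} Define $\tilde\vartheta,\tilde\vartheta'$ in the same way with larger $j$ and $R$, and let
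\[ \mathcal A=\tilde\vartheta\,\tilde\vartheta'(\hbar^{-1}hD_z)\,\tilde\vartheta . \]
This self-adjoint operator does not depend on $\hbar$, and $(1-\mathcal A)y$ is negligible for every $\hbar\in[1,2]$. Let $\pi$ be its spectral projector on $[\frac12,\infty)$, and $F$ the range of $\pi$. Then $(1-\pi)y$ is negligible.

Return for a moment to the original variables. The cutoff $\tilde\vartheta$ is supported in a fixed bounded set, and the frequencies lie in a set of volume $O(\Lambda^{d+2})$. Hence
\[ \dim F\le4\|\mathcal A\|_{HS}^2\lesssim\Lambda^{d+2}. \]
Each $g\in F$ equals $\mathcal Ag'$ with $\|g'\|\le2\|g\|$. So $g$ is supported in $\supp\tilde\vartheta$, and for large $n$ we have $\|\nabla_xg\|\sim\Lambda\|g\|$ and $\|\cL g\|\lesssim\Lambda^2\|g\|$. From \eqref{defL}, \eqref{coeff} and $V\ge0$,
\[ \pa_\hbar(\hbar^{-1}\cL g,g)=-\|\nabla_xg\|^2-\hbar^{-2}\iint V(\Re g)^2+O(h^2\Lambda^2)\|g\|^2\le-\|g\|^2 \]
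for $g\in F$ and large $n$.

By the min-max principle, each eigenvalue of the real symmetric operator $\hbar^{-1}\pi\cL\pi$ on $F$ decreases in $\hbar$ at a rate at least $1$. The set of $\hbar$ for which some eigenvalue lies in $[-\Lambda^{-d-3},\Lambda^{-d-3}]$ thus has measure $O(\Lambda_n^{-1})$. By the Borel-Cantelli lemma, almost every $\hbar$ avoids this set for all large $n$. We may require this for all the countably many choices of cutoffs. For such $\hbar$,
\[ \|\pi y\|\lesssim\Lambda^{d+3}\|\pi\cL\pi y\|\lesssim\Lambda^{d+3}\big(\|\cL y\|+\Lambda^2\|(1-\pi)y\|\big). \]
With \eqref{Ly}, this proves \eqref{trapped}.

\step{4. Low frequencies.}
For a small $\epsilon_1>0$, put
\[ y_n=\chi(hD_z/\epsilon_1)w_n,\qquad\xi_n=\Re y_n,\qquad\varphi_n=h\Im y_n, \]
\[ O_n=\{\lambda<\tau<2\},\qquad\mathbf e_n=\|\xi_n\|_{L^2(O_n)}+\|\varphi_n\|_{H^1(O_n)}, \]
with derivatives taken in the variables of level $n$. Let $\tilde O_n=\{1/C<\tau<C\}$ contain the balls $\tilde B_z$, $z\in O_n$, of Lemma \ref{lemell}, which we apply with $\theta/2$ in place of $\theta$.

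On $\tilde O_n$ write $\Lambda^{-2}\cL y_n=f_1+if_2$. The commutator with the frequency cutoff is supported in $|\zeta|\sim\epsilon_1$. So \eqref{trapped} bounds $f_1,f_2$ by $C\Lambda^{N+d+5}\cR$ in $L^2(\tilde O_n)$. With $g=(h^2\Delta+W)\xi_n$, the equation reads
\begin{equation}\label{lowsys}
V\xi_n=\mathsf D\varphi_n+f_1-g,\qquad\mathsf D\xi_n+(\Delta+h^{-2}W)\varphi_n=h^{-1}f_2 .
\end{equation}
Eliminating $\xi_n$ from the left side of the second equation gives
\[ (\mathsf DV^{-1}\mathsf D+\Delta+h^{-2}W)\varphi_n=h^{-1}f_2-\mathsf DV^{-1}(f_1-g)\qquad\text{on }\tilde O_n\cap\cD_{2\theta}. \]
This operator is uniformly elliptic, and its coefficients are bounded by \eqref{coeff}. Up to negligible terms, $\|g\|_{L^2(\tilde O_n)}$ is at most $C(\epsilon_1^2+h^2)$ times the norm of $\xi_n$ on a slightly larger set. Also $y_n$ and its derivatives are negligible where $t\ge c\tau$, for any fixed $c>0$.

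Apply Lemma \ref{lemell} (1), and sum the squares over a net of points $z$ for which the balls have bounded overlap. Then recover $\xi_n$ from the first equation in \eqref{lowsys}. The larger sets that appear are covered by the $O_{n'}$ with $|n'-n|\le j_0$, where $j_0$ is independent of $\epsilon_1$. On $O_{n'}$, the difference $y_n-y_{n'}$ is controlled by \eqref{trapped}, since its symbol vanishes near $\zeta=0$. We obtain, for every $\epsilon'>0$ and large $n$,
\[ \mathbf e_n\le\big(\epsilon'+C_{\epsilon'}(\epsilon_1^2+h^2)\big)\sum_{|n'-n|\le j_0}\mathbf e_{n'}+C_{\epsilon',\epsilon_1}\Lambda_n^{N+d+6}\cR . \]
Choose $\epsilon'$ small, then $\epsilon_1$ small, and use \eqref{apriori} for the finitely many remaining $n$. The quantity $\sup_n\Lambda_n^{-N-d-6}\mathbf e_n$ is finite because $\mathbf e_n\lesssim\|w\|$. So we can absorb the sum and bound this supremum by $C\cR$. Using $h^{-1}\le\Lambda$ and \eqref{trapped} once more, we conclude that for every $C$,
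\begin{equation}\label{all}
\{1/C\le\tau\le C,\ |k|\le C\}\quad\text{has order }d+7 .
\end{equation}

\step{5. Summation.}
We return to the original variables. Let $J_n=\chi(D_x/\Lambda_n)$ and $\psi_n=\chi(2C_2\lambda^n/\tau)$. Since $J_n\psi_nw\to w$,
\[ w=J_0\psi_0w+\sum_{n\ge1}(J_n-J_{n-1})\psi_nw+\sum_{n\ge1}J_{n-1}(\psi_n-\psi_{n-1})w . \]
The norm $\|\bc^{-\ell}g\|_{-N}$ is controlled both by $\|g\|_{L^2_tH^{-N}}$ and by $\|\bc^{-N-\ell}g\|$.

For $|t|\ge C\lambda^n$ with $C$ large, the $n$-th term of the first sum equals $(J_n-J_{n-1})\Pi w$. By \eqref{high}, these pieces contribute $O(T^{1/4}\cR)$ in total. By (f), the piece with $|t|\le C\lambda^n$ has $L^2_tH^{-N}$ norm $O(\Lambda_n^{-1/4}\cR)$.

Up to a negligible term, the $n$-th term of the second sum is supported where $\bc\sim\Lambda_n$. By \eqref{all} it contributes $O(\Lambda_n^{-1}\cR)$.

For $n\le n_1$ we bound the last two kinds of terms directly by $\|w\|_{-M}$. This gives
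\begin{equation}\label{sum}
\|\bc^{-\ell}w\|_{-N}\le C(T^{1/4}+\Lambda_{n_1}^{-1/4})\cR+C(n_1)\|w\|_{-M}.
\end{equation}
Finally, \eqref{scales} gives $\bc(t,x)\lesssim\bc(t',x)$ for $-1\le t\le t'<0$. So the map $g\mapsto\int_t^0g\,dt'$ has norm $O(T)$ for $\|\cdot\|_M$. By duality and the equation,
\[ \|w\|_{-M}\lesssim T\|\pa_tw\|_{-M}\lesssim T\big(\|f\|_{-N}+\|w\|_{2-M}\big)\lesssim T\big(\|f\|_{-N}+\|\bc^{-\ell}w\|_{-N}\big). \]
Insert this in \eqref{sum}, and choose first $n_1$ large and then $T$ small.
\end{proof}

\section{Proof of the main theorems}\label{sec5}

\begin{proof}[Proof of Theorem \ref{thm2}]
Fix $N\ge m+3d+12$, and a value of $\hbar$ for which Proposition \ref{proplin} holds. We seek a solution $u=U+\e$ of \eqref{NLSh}, that is,
\[ \cL_U\e=-\Psi-\cN(\e),\qquad\cL_U=\cL_0+\mathcal W=e^{i\phi/\hbar}\cL e^{-i\phi/\hbar}. \]
Here $\cL_0=i\hbar\pa_t+\hbar^2\Delta$, $\mathcal W$ is the differential of $|u|^{2\sigma}u$ at $U$, and $\cN$ is the quadratic remainder.

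Let $\Sigma^N=H^N\cap\la x\ra^{-N}L^2$. Let $X$ be the space whose norm is defined like $\|\cdot\|_N$, with $\bmm$ in place of $\bc$. Then $\|g\|_X\sim\|g\|_N+\|g\|_{L^2_t\Sigma^N}$. Let $Y$ be the space with norm $\|F\|_Y=\|\bc^\ell F\|_X$.

\step{1. A right inverse.}
Multiplication by $e^{\pm i\phi/\hbar}$ is bounded for all these norms. By Proposition \ref{proplin}, the symmetry of $\cL$ and the Riesz representation theorem, there is a real-linear operator $G$ with
\[ \cL_UGF=F\ \text{ on }(-T,0)\times\RR^d,\qquad\|GF\|_N\lesssim\epsilon\|\bc^\ell F\|_N . \]
We now add spatial decay. Let $G_0$ be the Duhamel operator of $\cL_0$, which has norm $O(T)$ on $L^2_t\Sigma^N$. Let $B_0$ be the operator with symbol $\chi(x/\la k\ra)$. This symbol is supported in $\{|x|\le2\la k\ra\}$, and each derivative gains a factor $\la k\ra^{-1}$. So $B_0$ and $[\Delta,B_0]$ map $H^N$ to $\Sigma^N$.

The operator $B=(1-\chi(x))(1-B_0)(1-\chi(x))$ differs from $1-B_0$ by an operator with Schwartz kernel. It only involves the region $|x|\ge1$, where $\bc\sim1$ and $\mathcal W$ is bounded with all derivatives. Hence $1-B$, $[\Delta,B]$ and $[\mathcal W,B]$ map $H^N$ to $\Sigma^N$. It follows that $\tilde G=(1-B)G+BG_0$ maps $Y$ to $X$, and
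\[ \cL_U\tilde G-1=-[\cL_U,B]G+[\cL_0,B]G_0+\mathcal WBG_0 \]
has norm $O(\epsilon+T)$ on $Y$. We fix $\epsilon$ and $T$ small. A Neumann series gives a bounded right inverse $\mathcal G:Y\to X$ of $\cL_U$.

\step{2. Fixed point.}
Let $\e=\mathcal GF$. The equation and $|\pa_t\bmm|\lesssim\bmm^3$ show that $\bmm^{N-2-|\alpha|}\pa_x^\alpha\e$ belongs to $H^1_tL^2_x\subset C([-T,0],L^2)$ for $|\alpha|\le N-2$. Sobolev's inequality on balls of radius $c/\bmm$ gives
\begin{equation}\label{pointwise}
|\pa_x^\alpha\e|\lesssim\bmm^{|\alpha|-N+d+2}\|F\|_Y,\qquad|\alpha|\le N-d-2 .
\end{equation}
By Proposition \ref{propWKB}, we have $|U|\gtrsim\bmm^{-d}$, $|U|^{2\sigma}\lesssim\bmm^2$ and $|\pa_x^\alpha U|\lesssim\bmm^{|\alpha|}|U|$. So $|\e|\le\frac12|U|$ when $\|F\|_Y$ is small. Moreover,
\[ \cN(\e)=|U|^{2\sigma}U\,g(\e/U), \]
where $g$ is smooth on the unit disc and vanishes to second order at $0$.

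Apply $\pa_x^\alpha$, $|\alpha|\le N$, to this expression. Each term is at least quadratic in $\e$ and its derivatives. We estimate the factor with the most derivatives in $X$. Every other factor has at most $N/2$ derivatives. By \eqref{pointwise}, after division by $|U|$, it gains $\bmm^{-N+2d+2}\le\bmm^{-\ell-2}$. The same argument applies to differences. Therefore, for small $F,F'$,
\[ \|\cN(\mathcal GF)-\cN(\mathcal GF')\|_Y\lesssim(\|F\|_Y+\|F'\|_Y)\|F-F'\|_Y . \]
By Proposition \ref{propWKB} (2), $\|\mathbf 1_{(-T',0)}\Psi\|_Y\to0$ as $T'\to0$. For small $T'$, the map
\[ F\mapsto-\mathbf 1_{(-T',0)}\Psi-\cN(\mathcal GF) \]
is thus a contraction on a small ball of $Y$. Its fixed point gives a solution $u=U+\mathcal GF$ of \eqref{NLSh} in $C([-T',0),H^{N-2})$.

\step{3. Properties of the solution.}
We have $\frac12A\le|u|\le\frac32A$. On bounded sets $A\sim\tau^{-a/\sigma}\sim r^{-\gamma}$, so \eqref{scales} gives (1).

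Away from $K$, $U$ is smooth up to $t=0$, and $\e\in C([-T',0],H^{N-2})$. This gives convergence in $C^m_{loc}(\RR^d\setminus K)$. By mass conservation, \eqref{rate} and Fatou's lemma, $\dist(\cdot,K)^{-\gamma}\in L^2_{loc}$. Since $|u|\lesssim\la x\ra^{-d}$ at infinity, dominated convergence completes the proof of (2).

Finally, let $x_0\in K$ and $\varrho=|t|^{1-a}$. Then \eqref{rate} gives
\[ \int_{|x-x_0|\le\varrho}|u(t)|^{d\sigma}dx\gtrsim\varrho^{d(1-\sigma\gamma)}\to\infty . \]
When $s_c\le1$ we have $H^1(B)\subset L^{d\sigma}(B)$, and (3) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Choose $\gamma>\frac2{p-1}$ with $\fd<d-2\gamma$, and let $K_*$ be given by Theorem \ref{thm2}. It consists of $q_*$ disjoint translates of $\mu K_*$, with $\dim_HK_*=\log q_*/\log(1/\mu)$. Choose an infinite set of generations with asymptotic density $\fd/\dim_HK_*$. At these generations keep all $q_*$ pieces, and at the others keep one.

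The result is a Cantor set $K$. At generation $n$ it has $\mu^{-n(\fd+o(1))}$ pieces, of diameter $O(\mu^n)$ and at mutual distances $\gtrsim\mu^n$. These coverings give $\dim_HK\le\fd$. The mass distribution principle, for the measure giving equal mass to the pieces, gives the reverse inequality. Apply Theorem \ref{thm2} to $K$.
\end{proof}

\appendix

\section{Existence of self-similar Euler flows}\label{appA}

\begin{proof}[Proof of Lemma \ref{lemprofile}]
For a radial flow on a simply connected domain, \eqref{Euler} is equivalent to
\[ \pa_tv+v\cdot\nabla v=\sigma^{-1}\nabla V,\qquad\pa_tV+v\cdot\nabla V+\sigma V\dv v=0 . \]
For $t<0$ put $y=|x||t|^{-\beta}$, $v=-\upsilon(y)x/|t|$ and $V=g(y)|x|^2/t^2$. Let $\upsilon_0=\frac{2(1-\beta)}{\sigma d}$. The condition $\beta>\beta_*$ means $\upsilon_0<\beta$. With $'=y\pa_y$, the system becomes
\[ g'+2g=-\sigma\big(\upsilon(1-\upsilon)+(\beta-\upsilon)\upsilon'\big),\qquad(\beta-\upsilon)(g'+2g)=\sigma g\big(\upsilon'-d(\upsilon_0-\upsilon)\big), \]
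or equivalently
\begin{equation}\label{ODE}
\upsilon'=\frac{d\,g(\upsilon_0-\upsilon)-(\beta-\upsilon)\upsilon(1-\upsilon)}{g+(\beta-\upsilon)^2},\qquad\big(\log[g(\beta-\upsilon)^\sigma]\big)'=-2-\sigma d\,\frac{\upsilon_0-\upsilon}{\beta-\upsilon}.
\end{equation}

\step{1. Negative times.}
In the variables $(\upsilon,1/g)$, the point $(\upsilon_0,0)$ is a saddle of an analytic vector field, with eigenvalues $-d$ and $2$. Its unstable manifold gives a solution which is analytic in $y^2$ near $0$, satisfies $y^2g\to1$, and depends smoothly on $\beta$. For $\beta=1$ it is $\upsilon=0$, $g=y^{-2}$, which corresponds to $\phi_1=t/2\sigma$. For $\beta<1$,
\[ \upsilon=\upsilon_0-\frac{(\beta-\upsilon_0)\upsilon_0(1-\upsilon_0)}{d+2}y^2+O(y^4). \]
The strip $0<\upsilon<\upsilon_0$ is forward invariant, since $\upsilon'>0$ at $\upsilon=0$ and $\upsilon'<0$ at $\upsilon=\upsilon_0$. So the solution is global, and the second equation in \eqref{ODE} gives $0<g\lesssim y^{-2}$. The first gives $\upsilon'\le Cg-c\upsilon$ for large $y$. Hence $\upsilon+g=O(y^{-c'})$ for some $c'>0$.

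\step{2. Continuation across $t=0$.}
Let $\xi=y^{-1/\beta}=-t|x|^{-1/\beta}$. Near $(\upsilon,g)=(0,0)$, \eqref{ODE} has the form
\[ \xi\pa_\xi\upsilon=\upsilon+\upsilon^2F_1+gF_2,\qquad\xi\pa_\xi\log g=2+\upsilon F_3+gF_4, \]
with $F_j$ analytic in $(\upsilon,g,\beta)$. By the decay just proved, $\tilde g=g/\xi^2$ has a positive limit as $\xi\to0$. Then $\tilde\upsilon=\upsilon/\xi$ has a finite limit. The pair $(\tilde\upsilon,\tilde g)$ solves
\[ \pa_\xi\tilde\upsilon=\tilde\upsilon^2F_1+\tilde gF_2,\qquad\pa_\xi\log\tilde g=\tilde\upsilon F_3+\xi\tilde gF_4, \]
which is regular at $\xi=0$. So it extends analytically across $\xi=0$, continuously in $\beta$. By compactness, the interval of extension is uniform for $\beta\in[\beta_0,1]$. The formulas $v=-x|x|^{-1/\beta}\tilde\upsilon(\xi)$ and $V=|x|^{2-2/\beta}\tilde g(\xi)$ give the required flow.
\end{proof}

\section{Proof of elliptic solvability}\label{appB}

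\begin{proof}[Proof of Lemma \ref{lemell}]
We use the following unique continuation theorem \cite[Theorem 17.2.6]{Ho}. If a solution of a second-order elliptic equation with smooth real coefficients on a connected open set vanishes on a nonempty open subset, then it vanishes identically.

(1) The function $t/\tau$ is uniformly Lipschitz for the metric, and $\tau\pa_t(t/\tau)=1+O(t/\tau)$. With (S2), this shows that each $z\in\cD_{3\theta}$ is joined to a point with $t=\frac72\theta\tau$ by a path of bounded length in $\{t\le\frac72\theta\tau\}$. For large $R$, the $3/R$-neighborhood of the path lies in $\tilde B_z$, and the $3/R$-ball about its endpoint is disjoint from $\cD_{3\theta}$.

Suppose the estimate fails for some $\epsilon>0$. Then there is a sequence of scales, operators $\cP_j$ and points $z_j$, with uniform constants, and functions $w_j$ such that
\[ \|w_j\|_{H^1(B_{z_j})}=1,\quad\|w_j\|_{L^2(\tilde B_{z_j})}\le\epsilon^{-1},\quad\|\cP_jw_j\|_{H^{-1}(\tilde B_{z_j})}+\|w_j\|_{L^2(\tilde B_{z_j}\setminus\cD_{3\theta})}\to0 . \]
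Translate $z_j$ to the origin, and divide $t$ by $\tau(z_j)$ and $x$ by $r(z_j)$. By (S1), after extraction the paths converge uniformly. On the $2/R$-neighborhood $\mathcal O$ of the limit path, the metrics and the coefficients converge in $C^\infty$.

By Caccioppoli's inequality, $w_j$ is bounded in $H^1_{loc}(\mathcal O)$, so a subsequence converges in $L^2_{loc}(\mathcal O)$. The limit solves a homogeneous elliptic equation on the connected set $\mathcal O$, and vanishes near the endpoint of the path. So it is zero. Caccioppoli's inequality now gives $\|w_j\|_{H^1(B_{z_j})}\to0$, a contradiction.

(2) Let $\{z_j\}$ be a maximal $\frac1{2R}$-separated subset of $\cD_{3\theta}$. By (S1), a ball of given radius contains a bounded number of the $z_j$. Apply (1) to the adjoint $\cP^*$, sum over $j$, and absorb the term with $\epsilon$. This gives
\[ \sum_j\|w\|_{L^2(B_{z_j})}\lesssim\sum_j\|\cP^*w\|_{L^2(B_{z_j})},\qquad w\in C_c^\infty(\cD_{3\theta}). \]
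Extend the functional $\cP^*w\mapsto(f,w)$ by the Hahn-Banach theorem. We get $\psi$ with $\cP\psi=f$ on $\cD_{3\theta}$ and $\sup_j\|\psi\|_{L^2(B_{z_j})}\lesssim\|f\|_{L^\infty}$. Interior elliptic estimates give the required bounds on $\cD_{2\theta}$, of every order if $f\in S(1)$. It remains to multiply $\psi$ by a function of $t/\tau$ which equals $1$ on $\cD_\theta$ and is supported in $\cD_{2\theta}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BMR} Y. Bahri, Y. Martel and P. Rapha\"el, Self-similar blow-up profiles for slightly supercritical nonlinear Schr\"odinger equations, \emph{Ann. Henri Poincar\'e} 22 (2021).
\bibitem{CHM} T. Cazenave, Z. Han and Y. Martel, Blowup on an arbitrary compact set for a Schr\"odinger equation with nonlinear source term, arXiv:1906.02983.
\bibitem{CN} T. Cazenave and I. Naumkin, Local existence, global existence, and scattering for the nonlinear Schr\"odinger equation, \emph{Commun. Contemp. Math.} 19 (2017).
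\bibitem{DF} J. Dahne and J.-L. Figueras, Self-similar singular solutions to the nonlinear Schr\"odinger and the complex Ginzburg-Landau equations, preprint (2024).
\bibitem{DS} R. Donninger and B. Sch\"orkhuber, Self-similar blowup for the cubic Schr\"odinger equation, preprint (2024).
\bibitem{Ge} P. G\'erard, Remarques sur l'analyse semi-classique de l'\'equation de Schr\"odinger non lin\'eaire, \emph{S\'eminaire EDP, \'Ecole Polytechnique} (1992--1993).
\bibitem{HR} J. Holmer and S. Roudenko, A class of solutions to the 3d cubic nonlinear Schr\"odinger equation that blow-up on a circle, arXiv:1002.2407.
\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III, IV}, Springer, 1985.
\bibitem{KV} R. Killip and M. Visan, Smooth solutions to the nonlinear wave equation can blow up on Cantor sets, arXiv:1103.5257.
\bibitem{Li} Z. Li, Mode stability for self-similar blowup of slightly supercritical NLS: II. high-energy spectrum, arXiv:2507.11259.
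\bibitem{MM} A. Malchiodi and M. Montenegro, Boundary concentration phenomena for a singularly perturbed elliptic problem, \emph{Comm. Pure Appl. Math.} 55 (2002).
\bibitem{MD} \emph{Mass decomposition at finite-time blow-up for the focusing mass-critical nonlinear Schr\"odinger equation}, preprint, arXiv:2612.14629.
\bibitem{Me} F. Merle, Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity, \emph{Comm. Math. Phys.} 129 (1990).
\bibitem{MR} F. Merle and P. Rapha\"el, Profiles and quantization of the blow up mass for critical nonlinear Schr\"odinger equation, \emph{Comm. Math. Phys.} 253 (2005).
\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations, \emph{Invent. Math.} 227 (2022).
\bibitem{MRS1} F. Merle, P. Rapha\"el and J. Szeftel, Stable self-similar blow-up dynamics for slightly $L^2$ super-critical NLS equations, \emph{Geom. Funct. Anal.} 20 (2010).
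\bibitem{MRS2} F. Merle, P. Rapha\"el and J. Szeftel, On collapsing ring blow-up solutions to the mass supercritical nonlinear Schr\"odinger equation, \emph{Duke Math. J.} 163 (2014).
\bibitem{Ra} P. Rapha\"el, Existence and stability of a solution blowing up on a sphere for an $L^2$-supercritical nonlinear Schr\"odinger equation, \emph{Duke Math. J.} 134 (2006).
\bibitem{RS} P. Rapha\"el and J. Szeftel, Standing ring blow up solutions to the $N$-dimensional quintic nonlinear Schr\"odinger equation, \emph{Comm. Math. Phys.} 290 (2009).
\bibitem{Ta} M. Taylor, Reflection of singularities of solutions to systems of differential equations, \emph{Comm. Pure Appl. Math.} 28 (1975).
\bibitem{Th} L. Thomann, Instabilities for supercritical Schr\"odinger equations in analytic manifolds, \emph{J. Differential Equations} 245 (2008).
\bibitem{ZK} V. E. Zakharov and E. A. Kuznetsov, Quasiclassical theory of three-dimensional wave collapse, \emph{Sov. Phys. JETP} 64 (1986), 773.
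\bibitem{Zwi} I. Zwiers, Standing ring blowup solutions for cubic nonlinear Schr\"odinger equations, \emph{Anal. PDE} 4 (2011).
\bibitem{Zw} M. Zworski, \emph{Semiclassical Analysis}, Graduate Studies in Mathematics 138, AMS, 2012.
\end{thebibliography}

\end{document}
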